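\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The sharp condition for uniqueness of bounded solutions]{The sharp continuity condition for uniqueness of bounded solutions of conservation laws and degenerate parabolic equations}
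\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much continuity the flux needs for bounded entropy solutions of $u_t+\diver f(u)=\LL\varphi(u)$ in $\R^d$, $d\geq2$, to be unique. For locally Lipschitz $\varphi$, uniqueness and $L^1$ contraction hold for all fluxes with modulus of continuity $\omega$ if and only if
\[
\int_0^1\omega(r)^{-\frac d{d-1}}\dd r=\infty .
\]
Here $\LL$ is the Laplacian or a L\'evy operator with some fractional moment, and the diffusion may be absent, strongly degenerate, or uniformly parabolic. In particular, the classical H\"older exponent $1-1/d$ is optimal in every dimension, and so is its anisotropic version. For the Laplacian and the fractional Laplacians, the exponent is the same for every continuous $\varphi$. Below the threshold we construct a smooth initial datum, belonging to $L^p$ for all $p>1$, with a continuum of solutions.
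\end{abstract}

\maketitle

\section{Introduction}

This paper is about the uniqueness of bounded solutions of the Cauchy problem
\begin{equation}\label{E}
\begin{cases}
u_t+\diver f(u)-\LL\varphi(u)=0 &\text{in }\ Q_T:=\R^d\times(0,T),\\
u(x,0)=u_0(x) &\text{on }\ \R^d,
\end{cases}
\end{equation}
in dimension $d\geq2$. The diffusion operator $\LL$ is the Laplacian $\Delta$ or a L\'evy operator
\[
\mathcal L^\mu[\phi](x):=\int_{|z|>0}\big(\phi(x+z)-\phi(x)-z\cdot D\phi(x)\mathbf 1_{|z|\leq1}\big)\dd\mu(z).
\]
The first four assumptions below are always in force. The last one is used only where it is mentioned.
\begin{align}
&f=(f_1,\dots,f_d)\in C(\R,\R^d);\tag{$\textup{A}_f$}\\
&\varphi\in C(\R)\text{ is non-decreasing};\tag{$\textup{A}_\varphi$}\\
&u_0\in L^\infty(\R^d);\tag{$\textup{A}_{u_0}$}\\
&\mu\geq0\text{ is a Radon measure on $\R^d\setminus\{0\}$ with }\textstyle\int |z|^2\wedge1\dd\mu<\infty;\tag{$\textup{A}_\mu$}\\
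&\textstyle\int_{|z|>1}|z|^\beta\dd\mu<\infty\text{ for some }\beta\in(0,1].\tag{$\textup{A}_\mu^\beta$}\label{Amb}
\end{align}

\begin{remark}
The choice $\varphi=0$ gives scalar conservation laws. Assumption \eqref{Amb} holds for the fractional Laplacians $-(-\Delta)^{\alpha/2}$, $\alpha\in(0,2)$, and for all tempered L\'evy measures.
\end{remark}

Uniqueness for \eqref{E} is normally deduced from the $L^1$ contraction
\begin{equation}\label{contr}
\int_{\R^d}(u-v)^+(x,t)\dd x\leq\int_{\R^d}(u_0-v_0)^+(x)\dd x
\end{equation}
for entropy solutions. For locally Lipschitz $f$ and $\varphi$ the theory is well developed. It starts with Kru\v zkov \cite{Kru70} for $\varphi=0$, Carrillo \cite{Car99} for local diffusion, and Alibaud \cite{Ali07} and Cifani and Jakobsen \cite{CiJa11} for non-local diffusion. Endal and Jakobsen \cite{EnJa14} obtained localized forms of \eqref{contr} for merely bounded solutions, using test functions built from a dual equation. For local diffusions the optimal weights were later found in \cite{AlEnJa24}.

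When $f$ is not Lipschitz, small waves can be arbitrarily fast, and mass may arrive from infinity. The H\"older exponent $1-1/d$ appears in this connection already in the work of B\'enilan \cite{Ben72} and of Kru\v zkov and Hildebrand \cite{KrHi74}. For $\varphi=0$, Kru\v zkov and Panov \cite{KrPa90,KrPa94} and B\'enilan and Kru\v zkov \cite{BeKr96} proved uniqueness under anisotropic conditions and conditions of Osgood type. For $f_i\in C^{\gamma_i}_{\rm loc}$ these amount to
\begin{equation}\label{BK}
\gamma_1+\dots+\gamma_d\geq d-1 .
\end{equation}
The case $\LL=\Delta$ was studied by Maliki and Tour\'e \cite{MaTo03}, and Andreianov and Maliki \cite{AnMa10} reached $f\in C^{1-1/d}_{\rm loc}$ with any continuous $\varphi$. Andreianov and Brassart \cite{AnBr20} treated the fractional Laplacian under H\"older type conditions. With no condition on the modulus one still has largest and smallest solutions, see \cite{AnBeKr00,Pan19}.

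Less is known in the negative direction. Kru\v zkov and Panov \cite{KrPa90,KrPa94} gave counterexamples for conservation laws in the plane, with $\gamma_1+\gamma_2<1$. Adding dummy variables gives non-uniqueness for $f\in C^\gamma$, $\gamma<1/2$, in all dimensions. To our knowledge, the range $1/2\leq\gamma<1-1/d$ has been open for every $d\geq3$, and no counterexample with non-degenerate diffusion has been known in any dimension. The recent examples in \cite{GhSyVe26} concern $x$-dependent fluxes and unbounded solutions.

We settle both questions, and we do so for general moduli of continuity. The dividing line is the Osgood type condition
\begin{equation}\label{O}\tag{O}
\int_0^1\frac{\dd r}{\omega(r)^{d/(d-1)}}=\infty .
\end{equation}
Under \eqref{O} we prove a localized $L^1$ contraction for \eqref{E}. When \eqref{O} fails, we construct one flux with modulus $\omega$ for which uniqueness fails with or without diffusion.

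The condition can be explained as follows. To carry a unit flux through the sphere of radius $r$, the difference of two solutions needs an amplitude $\veps(r)$ with $r^{d-1}\omega(\veps(r))\approx1$. The mass of such a stream, which is also the time it takes to arrive from infinity, is $\int^\infty\veps(r)r^{d-1}\dd r$. This is finite exactly when \eqref{O} fails.

The difficulty is to realize this stream with actual entropy solutions. Letting mass travel in from infinity along a shock is an idea from the planar examples of Kru\v zkov and Panov. A shock, however, compresses a perturbation only in its normal direction, and the computation above requires a stream that narrows at the same rate in all $d-1$ transversal directions. Our main new ingredient is an explicit self-similar system of contact discontinuities which refracts the stream inside the shock and achieves this without loss of mass. The total variation of the resulting solutions can be made arbitrarily small, and this is why they survive diffusion.

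Section \ref{sec:main} contains the definitions and main results, and Section \ref{sec:cons} their consequences. Auxiliary results are collected in Section \ref{sec:aux}. The two main theorems are proved in Sections \ref{sec:pos} and \ref{sec:neg}.

\subsection*{Notation}
We write $a^\pm=\max\{\pm a,0\}$, $s^\pm(a)=\pm\mathbf 1_{\pm a>0}$, $B_R=\{|x|<R\}$, and $\|\cdot\|_1$ for the norm of $L^1(\R^d)$. The $x$-gradient is $D$, and $\LL^*$ is the formal adjoint of $\LL$. A \emph{modulus} is a continuous, concave, non-decreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(r)>0$ for $r>0$. Thus $\omega(r)/r$ is non-increasing. We write $f\in C^\omega_{\rm loc}$ if $|f(a)-f(b)|\leq C\omega(|a-b|)$ on every bounded interval. We fix a radial, radially non-increasing $0\leq\varrho\in C_c^\infty(B_1)$ with $\int\varrho=1$.

\section{Entropy formulation and main results}\label{sec:main}

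We use the notion of solution from \cite{EnJa14}. For $\LL=\mathcal L^\mu$ and $r>0$, let
\[
\LL^r[\phi](x):=\int_{|z|>r}\big(\phi(x+z)-\phi(x)\big)\dd\mu(z),\qquad \LL_r:=\LL-\LL^r .
\]

\begin{definition}[Entropy solutions]\label{def}
A function $u\in L^\infty(Q_T)\cap C([0,T];L^1_{\rm loc}(\R^d))$ is an entropy solution of \eqref{E} if $u(\cdot,0)=u_0$ and, for both signs, all $k\in\R$, and all $0\leq\phi\in C_c^\infty(Q_T)$,
\[
\iint_{Q_T}(u-k)^\pm\phi_t+s^\pm(u-k)\big(f(u)-f(k)\big)\cdot D\phi+I^\pm\dd x\dd t\geq0 .
\]
\begin{enumerate}[(a)]
\item If $\LL=\Delta$, then $I^\pm=(\varphi(u)-\varphi(k))^\pm\Delta\phi$, and we also require that $\varphi(u)\in L^2(0,T;H^1_{\rm loc}(\R^d))$.
\item If $\LL=\mathcal L^\mu$, then $I^\pm=(\varphi(u)-\varphi(k))^\pm\LL_r^*\phi+s^\pm(u-k)\LL^r[\varphi(u)]\phi$, and the inequality is required for all $r>0$.
\end{enumerate}
\end{definition}

Since $s^\pm(u-k)\LL^r[\varphi(u)]\leq\LL^r[(\varphi(u)-\varphi(k))^\pm]$, in both cases
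\begin{equation}\label{kruz}
|u-k|_t+\diver\big(\operatorname{sign}(u-k)(f(u)-f(k))\big)\leq\LL|\varphi(u)-\varphi(k)|\quad\text{in }\mathcal D'(Q_T).
\end{equation}

\subsection*{Main results}
We first recall the known result for integrable data. See \cite{Car99,KaRi03,MaTo03} for the local case and \cite{CiJa11,CiJa14} for the non-local case.

\begin{theorem}\label{known}
Let $f$ and $\varphi$ be locally Lipschitz and $u_0\in L^1\cap L^\infty(\R^d)$. Then \eqref{E} has an entropy solution $u\in C([0,T];L^1(\R^d))$ with $\|u\|_{L^\infty}\leq\|u_0\|_{L^\infty}$. Any two such solutions satisfy \eqref{contr}.
\end{theorem}

Our first theorem is a localized contraction for non-Lipschitz fluxes. One of its cases involves the condition
\begin{equation}\label{reg}
\omega(\theta r)\leq C_0\theta^\gamma\omega(r)\qquad\text{for all }\theta,r\in(0,1].
\end{equation}

\begin{theorem}[$L^1$ contraction]\label{pos}
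Assume one of the following.
\begin{enumerate}[(a)]
\item $\varphi$ is locally Lipschitz, $f\in C^\omega_{\rm loc}$, and \eqref{O} holds.
\item $\varphi$ is locally Lipschitz, $f_i\in C^{\gamma_i}_{\rm loc}$ with $\gamma_i\in(0,1)$, and \eqref{BK} holds.
\item $\LL=-(-\Delta)^{\alpha/2}$ with $\alpha\in(0,2]$, $f\in C^\omega_{\rm loc}$, and \eqref{O} holds. If $1\leq\alpha<d$, then also \eqref{reg} holds for some $\gamma\in(1-\frac1\alpha,1)$.
\end{enumerate}
Then for all $M,R,\eta>0$ there is $\Phi\in L^1(\R^d)$ with $0\leq\Phi\leq1$ such that
\begin{equation}\label{local}
\int_{B_R}(u-v)^+(x,t)\dd x\leq\int_{\R^d}(u_0-v_0)^+\,\Phi\dd x+\eta
\end{equation}
for all $t\in[0,T]$ and all entropy solutions $u,v$ bounded by $M$. The weight $\Phi$ depends on $f$ and $\varphi$ only through upper bounds for their moduli of continuity on $[-M,M]$.
\end{theorem}

The main result of the paper is the converse.

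\begin{theorem}[Non-uniqueness]\label{neg}
Let $\omega_1,\dots,\omega_d$ be moduli of one of the following two kinds.
\begin{enumerate}[(a)]
\item $\omega_1=\dots=\omega_d=\omega$, and \eqref{O} fails.
\item $\omega_i(r)=r^{\gamma_i}$ with $\gamma_i\in(0,1)$, and \eqref{BK} fails.
\end{enumerate}
Then there is a flux $f$, with $f_i\in C^{\omega_i}_{\rm loc}$ and locally Lipschitz on $\R\setminus\{0\}$, which has the following property.

Let $T>0$, let $\LL=\Delta$ or $\LL=\mathcal L^\mu$ with \eqref{Amb}, and let $\varphi(s)-\varphi(0)=O(|s|)$ as $s\to0$. Then there is $u_0\in C^\infty(\R^d)$ with
\[
\lim_{|x|\to\infty}u_0(x)=0,\qquad Du_0\in L^1(\R^d),\qquad u_0\in L^p(\R^d)\ \text{ for all }p>1,
\]
for which \eqref{E} has a continuum of distinct entropy solutions.
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item For $\varphi=0$, sufficient conditions of the type used in Theorem \ref{pos} are due to \cite{KrPa90,KrPa94,BeKr96}, and we claim no novelty in that case. The point of the theorem is that diffusion does not change them.
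\item Theorem \ref{neg} says that the class of fluxes with the given moduli contains a bad flux. It does not say that every rough flux is bad.
\item We do not know if \eqref{Amb} can be removed from Theorem \ref{neg}, or \eqref{reg} from Theorem \ref{pos} (c).
\end{enumerate}
\end{remark}

\section{Consequences}\label{sec:cons}

\begin{corollary}[Well-posedness]\label{wp}
Under the assumptions of Theorem \ref{pos}, problem \eqref{E} has exactly one entropy solution for each $u_0\in L^\infty(\R^d)$. Any two entropy solutions satisfy \eqref{contr}, and hence the comparison principle.
\end{corollary}

\begin{proof}
Using $\Phi\leq1$ and letting $R\to\infty$ and $\eta\to0$ in \eqref{local}, we get \eqref{contr} and uniqueness. For existence, let $f_N,\varphi_N$ be mollifications of $f,\varphi$, and let $u_N$ be the solution from Theorem \ref{known} with datum $u_0\mathbf 1_{B_N}$. Estimate \eqref{local} applies to $u_N$ and $u_N(\cdot+h,\cdot)$, with $\Phi$ independent of $N$. The data are uniformly bounded and precompact in $L^1_{\rm loc}$, so \eqref{equi} below holds. Lemma \ref{compact} then gives a solution.
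\end{proof}

We say that a class of fluxes is a \emph{uniqueness class} for $(\LL,\varphi)$ if \eqref{E} has at most one entropy solution for every $f$ in the class and every $u_0\in L^\infty(\R^d)$.

\begin{corollary}[Sharp conditions]\label{iff}
Let $\LL=\Delta$, or $\LL=\mathcal L^\mu$ with \eqref{Amb}.
\begin{enumerate}[(a)]
\item If $\varphi$ is locally Lipschitz, then $C^\omega_{\rm loc}$ is a uniqueness class if and only if \eqref{O} holds.
\item If $\varphi$ is locally Lipschitz and $\gamma_i\in(0,1)$, then $C^{\gamma_1}_{\rm loc}\times\dots\times C^{\gamma_d}_{\rm loc}$ is a uniqueness class if and only if \eqref{BK} holds.
\item Let $\LL=-(-\Delta)^{\alpha/2}$, $\alpha\in(0,2]$, and let $\varphi$ be merely continuous. Then $C^\gamma_{\rm loc}$ is a uniqueness class if and only if $\gamma\geq1-1/d$. If $\alpha<1$ or $\alpha=d=2$, the equivalence in (a) holds for all $\omega$.
\end{enumerate}
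\end{corollary}

\begin{proof}
Sufficiency is Corollary \ref{wp}. In (c), note that $\omega(r)=r^{1-1/d}$ satisfies \eqref{reg} with exponent $1-\frac1d>1-\frac1\alpha$ when $\alpha<d$. For necessity, pick a point $c$ where the monotone function $\varphi$ is differentiable. Apply Theorem \ref{neg} to $\varphi(c+\cdot)$ and add $c$ to the solutions. They then solve \eqref{E} with the flux $f(\cdot-c)$.
\end{proof}

\begin{remark}
If $\omega(r)=r^{1-1/d}|\log r|^\theta$ near $0$, then \eqref{O} holds exactly when $\theta\leq1-1/d$. Taking $\theta=1$, we get a single flux, H\"older continuous of every order below $1-1/d$, for which bounded solutions of the uniformly parabolic equation $u_t+\diver f(u)=\Delta u$ are not determined by their initial data.
\end{remark}

\section{Auxiliary results}\label{sec:aux}

For two entropy solutions $u$ and $v$, we write
\[
w:=(u-v)^+,\qquad J:=\mathbf 1_{u>v}\big(f(u)-f(v)\big),\qquad W:=(\varphi(u)-\varphi(v))^+ .
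\]

\begin{proposition}[Kato inequality]\label{kato}
For $\tau\in[0,T]$ and $0\leq\Gamma\in C_c^\infty(\R^d\times[0,T])$,
\begin{equation}\label{K}
\int (w\Gamma)(x,\tau)\dd x\leq\int (w\Gamma)(x,0)\dd x+\iint_{Q_\tau}w\Gamma_t+J\cdot D\Gamma+W\LL^*\Gamma\dd x\dd t .
\end{equation}
The same holds for $\pi*\Gamma$, where $\pi$ is any probability measure on $\R^d$.
\end{proposition}

\begin{proof}
By continuity in time, it is enough to consider $\Gamma\in C_c^\infty(Q_T)$ and $\tau=T$. For $\LL=\Delta$ the inequality is then \cite[Theorem 3.9]{MaTo03}; see also \cite{AnMa10}.

For $\LL=\mathcal L^\mu$ it is \cite[Proposition 4.2]{EnJa14}, stated there for locally Lipschitz $f$ and $\varphi$. The doubling of variables in that proof uses only that $f(u),f(v),\varphi(u),\varphi(v)$ are bounded and that $\varphi$ is monotone. Take the test function there to be $\Gamma(x,t)$ times a mollifier in $(x-y,t-s)$. This gives \eqref{K} with $v(x,t)$ replaced by $v(y,s)$, averaged against the mollifier. Now $w,J,W$ are bounded continuous functions of $(u,v)$, the functions $\Gamma_t,D\Gamma,\LL^*\Gamma$ are integrable, and translations are continuous in $L^1_{\rm loc}$. Hence the mollifier can be removed.

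For the last claim, apply \eqref{K} to the translates of $\Gamma$ and integrate with respect to $\pi$.
\end{proof}

\begin{lemma}[Compactness]\label{compact}
Let $f_N\to f$ and $\varphi_N\to\varphi$ locally uniformly, where $f_N,\varphi_N$ are locally Lipschitz and $\varphi_N$ is non-decreasing. Let $u_N$ be corresponding solutions from Theorem \ref{known}, with uniformly bounded data converging to $u_0$ in $L^1_{\rm loc}$. Assume that
\begin{equation}\label{equi}
\lim_{h\to0}\ \sup_{N,t}\|u_N(\cdot+h,t)-u_N(\cdot,t)\|_{L^1(B_R)}=0\qquad\text{for all }R>0 .
\end{equation}
Then a subsequence converges in $C([0,T];L^1_{\rm loc})$ to an entropy solution of \eqref{E}.
\end{lemma}

\begin{proof}
By the equation, each fixed spatial mollification of $u_N$ is Lipschitz in $(x,t)$, uniformly in $N$. Together with \eqref{equi}, this gives a subsequence converging in $C([0,T];L^1_{\rm loc})$ and a.e.\ to some $u$. The entropy inequalities pass to the limit for all $k$ such that $\{u=k\}$ is a null set. The remaining $k$ are reached from above for the sign $+$ and from below for the sign $-$.

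When $\LL=\Delta$, test the equation with $\varphi_N(u_N)\zeta^2$, $\zeta\in C_c^\infty(\R^d)$, using the weak chain rule in time \cite{Car99}. By Young's inequality, $\iint|D\varphi_N(u_N)|^2\zeta^2$ is bounded in terms of $T$, $\zeta$, and the suprema of $|u_N|$, $|f_N(u_N)|$, $|\varphi_N(u_N)|$. Hence $\varphi(u)\in L^2(0,T;H^1_{\rm loc})$.
\end{proof}

The next lemma is a variant of Kuznetsov's estimate \cite{Kuz76}. Its constant does not depend on $f$ or $\varphi$.

\begin{lemma}\label{kuz}
Let $f,\varphi$ be locally Lipschitz with $\varphi(0)=0$. Assume \eqref{Amb}, or that $\LL=\Delta$ and $\beta=1$. Let $u$ be a solution from Theorem \ref{known}, and let $U\in C([0,T];L^1(\R^d))$ be an entropy solution of $U_t+\diver f(U)=0$. If
\[
\|U(\cdot+h,t)-U(\cdot,t)\|_1+\|\varphi(U(\cdot+h,t))-\varphi(U(\cdot,t))\|_1\leq E|h|^\beta
\]
for all $h$ and $t$, then for all $\tau\in[0,T]$,
\[
\|(u-U)(\cdot,\tau)\|_1\leq\|(u-U)(\cdot,0)\|_1+C(\LL,\beta,T)\,E .
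\]
\end{lemma}

\begin{proof}
Let $e(t)=\iint|u(x,t)-U(y,t)|\varrho(x-y)\dd x\dd y$. It differs from $\|(u-U)(\cdot,t)\|_1$ by at most $E$. We double the variables in \eqref{kruz} and in the entropy inequality for $U$, keep the spatial kernel $\varrho(x-y)$ fixed, and remove the time mollifier. No spatial cut-off is needed, since both solutions are integrable. The convection terms cancel, and we obtain
\[
e(\tau)\leq e(0)+\int_0^\tau\!\!\iint|\varphi(u(x,t))-\varphi(U(y,t))|\,(\LL^*\varrho)(x-y)\dd x\dd y\dd t .
\]
Since $\int\LL^*\varrho=0$, we may subtract $|\varphi(u(x,t))-\varphi(U(x,t))|$ from the first factor. The last term is then at most $TE\int|h|^\beta|\LL^*\varrho(h)|\dd h$, and this integral is finite by the assumption on $\LL$.
\end{proof}

Finally, we recall the Rankine--Hugoniot and Ole\u\i nik conditions.

\begin{lemma}\label{oleinik}
Let $U$ be compactly supported and constant on each cell of a finite polyhedral decomposition of $\R^d\times[0,T]$. Assume that on each face separating values $U^-<U^+$, with normal $n=(n_t,n_x)$ pointing to the side of $U^+$,
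\begin{equation}\label{Ol}
(s-U^+)n_t+\big(f(s)-f(U^+)\big)\cdot n_x\geq0\quad\text{for }s\in[U^-,U^+],
\end{equation}
with equality at $s=U^-$. Then $U\in C([0,T];L^1(\R^d))$, and $U$ is an entropy solution of $U_t+\diver f(U)=0$.
\end{lemma}

\begin{proof}
The equality rules out faces in $\{t=\text{const}\}$, which gives the continuity. For either sign, the distribution $\partial_t(U-k)^\pm+\diver\big(s^\pm(U-k)(f(U)-f(k))\big)$ is a measure carried by the faces. For $|n|=1$, its density is $0$ if $k\notin(U^-,U^+)$, and otherwise it is minus the left-hand side of \eqref{Ol} at $s=k$.
\end{proof}

\section{Proof of Theorem \ref{pos}}\label{sec:pos}

In cases (a) and (c), we multiply $\omega$ by a constant so that $|J|\leq\omega(w)$, and set
\[
H_\delta(\xi):=\sup_{0\leq r\leq2M}\big(\omega(r)|\xi|-\delta r\big),\qquad\xi\in\R^d,\ \delta>0 .
\]
In case (b), we have $|J_i|\leq C_fw^{\gamma_i}$, and we replace $\omega(r)|\xi|$ by $C_f\sum_ir^{\gamma_i}|\xi_i|$. In all cases $H_\delta$ is convex and non-negative, and
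\begin{equation}\label{young}
J\cdot\xi-\delta w\leq H_\delta(\xi)\qquad\text{in $Q_T$, for all }\xi\in\R^d .
\end{equation}

\begin{lemma}\label{cutoff}
For $\delta,\eta,R>0$ there is $\chi\in C_c^\infty(\R^d)$ with $0\leq\chi\leq1$, $\chi=1$ on $B_R$, and $\int H_\delta(D\chi)\dd x\leq\eta$.

In cases (a) and (c), let \eqref{reg} hold for some $\gamma\in[0,1)$, as it always does for $\gamma=0$, and put $p=1/(1-\gamma)$. Then $\chi$ can be taken radial and radially non-increasing, with
\begin{equation}\label{dil}
\int H_\delta(s^{-1}D\chi)\dd x\leq\eta s^{-p}\qquad\text{for all }s\geq1 .
\end{equation}
\end{lemma}

\begin{proof}
We start with cases (a) and (c). Fix $\eta'>0$. For $r\geq r_0$, with $r_0\geq R+1$ large, let $\veps(r)\in(0,1]$ be the smallest solution of $\omega(\veps)=\eta'r^{1-d}$. By Tonelli's theorem and \eqref{O},
\[
\int_{r_0}^\infty\frac{\veps(r)}{\omega(\veps(r))}\dd r=\frac1{\eta'}\int_{r_0}^\infty\veps(r)r^{d-1}\dd r=\frac1{d\eta'}\int_0^1\Big[\Big(\frac{\eta'}{\omega(a)}\Big)^{\frac d{d-1}}-r_0^d\Big]^+\dd a=\infty .
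\]
Hence the Lipschitz function
\[
\chi_0(x):=\Big(1-\delta\int_{r_0}^{\max\{|x|,r_0\}}\frac{\veps(r)}{\omega(\veps(r))}\dd r\Big)^+
\]
has compact support. Where $D\chi_0\neq0$, we have $|D\chi_0|=\delta\veps/\omega(\veps)$ with $\veps=\veps(|x|)$. The quantity $\omega(r)|D\chi_0|/s-\delta r$ is then non-positive for $r\geq\veps$. For $r=\theta\veps$ with $\theta<1$, it is at most $\delta\veps(C_0\theta^\gamma/s-\theta)\leq\delta\veps(C_0/s)^p$. Since $\delta\veps=\eta'|x|^{1-d}|D\chi_0|$, we get
\[
\int H_\delta(s^{-1}D\chi_0)\dd x\leq|\partial B_1|\,\eta'(C_0/s)^p .
\]
By Jensen's inequality, $\chi=\varrho*\chi_0$ satisfies the same bound. It remains to take $\eta'$ small.

In case (b), let $p_i=1/(1-\gamma_i)>1$. Then $\sum_i1/p_i\leq1$, and $H_\delta(\xi)\leq C_\delta\sum_i|\xi_i|^{p_i}$ by Young's inequality. Fix $\zeta\in C_c^\infty(\R^d;[0,1])$ equal to $1$ on $B_R$, and let
\[
\chi(x)=\frac1n\sum_{j=1}^n\zeta\big(R_j^{-1/p_1}x_1,\dots,R_j^{-1/p_d}x_d\big),
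\]
where $1\leq R_1<R_2<\dots$ grow so fast that the gradients of the terms have disjoint supports. Then $\int|\partial_i\chi|^{p_i}\leq Cn^{1-p_i}$, which tends to $0$ as $n\to\infty$.
\end{proof}

As in \cite{Ali07,EnJa14}, we now average a test function for the convection against a kernel adapted to the diffusion. In case (c) the average is superharmonic, an idea from \cite{AnMa10,AnBr20}.

\begin{proof}[Proof of Theorem \ref{pos}]
Since $\int_{B_R}w\leq2M|B_R|$, it suffices to find, for each small $\delta>0$, an integrable $\tilde\Phi$ with $0\leq\tilde\Phi\leq1+\delta$ and
\begin{equation}\label{goal}
(1-C\delta)\int_{B_R}w(x,\tau)\dd x\leq\int w(x,0)\tilde\Phi\dd x+C\delta\qquad\text{for }\tau\in[0,T],
\end{equation}
where $C$ does not depend on $\delta$. We then take $\Phi=\tilde\Phi/(1+\delta)$.

Let $\Theta$ be smooth, with $\Theta=0$ on $(-\infty,0]$, $0\leq\Theta'\leq1$, and $\Theta(a)\geq a-\delta$. For $\chi$ as in Lemma \ref{cutoff} and $s\geq1$, put
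\[
\Gamma^s(x,t):=\Theta\big(\chi(x/s)-\delta t\big).
\]
Then $0\leq\Gamma^s\leq1$, and $\Gamma^s\geq1-(1+T)\delta$ where $\chi(x/s)=1$. By \eqref{young},
\begin{equation}\label{defect}
w\,\partial_t\Gamma^s+J\cdot D\Gamma^s\leq H_\delta\big(s^{-1}D\chi(x/s)\big),
\end{equation}
and this remains true if $(w,J)$ is evaluated at any other point.

\medskip
\noindent\emph{Cases (a) and (b).}
Here $W\leq L_\varphi w$ for some $L_\varphi>0$. Let $\lambda=\delta/L_\varphi$ and $\pi=\lambda\int_0^\infty e^{-\lambda t}P_t\dd t$, where $(P_t)$ is the convolution semigroup of probability measures generated by $\LL^*$. For $0\leq\phi\in C_c^\infty(\R^d)$,
\[
\LL^*(\pi*\phi)=\lambda(\pi*\phi-\phi)\leq\lambda\,\pi*\phi .
\]
Choose $R'$ with $\pi(B_{R'})\geq1-\delta$, and take $\chi$ from Lemma \ref{cutoff} with $\eta=\delta$ and radius $R+R'$. The function $\Gamma=e^{-\delta t}\pi*\Gamma^1$ satisfies $W\LL^*\Gamma\leq\delta w\Gamma$. By \eqref{defect}, the last integrand in \eqref{K} is therefore at most $\pi*H_\delta(D\chi)$, whose integral over $Q_T$ is at most $T\delta$. This proves \eqref{goal} with $\tilde\Phi=\Gamma(\cdot,0)$.

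\medskip
\noindent\emph{Case (c) with $\alpha<d$.}
Take $\chi$ with $\eta=\delta$. We have \eqref{dil} with $p>\alpha$, where we use $\gamma=0$ if $\alpha<1$. Let
\[
\psi:=(d-\alpha)\int_1^\infty\Gamma^s\,s^{\alpha-d-1}\dd s,\qquad\nu:=-\LL\psi .
\]
For fixed $t$, the function $\Gamma^1$ is a positive superposition of indicators $\mathbf 1_{B_a}$. Hence $\psi$ is the same superposition of the functions $\min\{1,(a/|x|)^{d-\alpha}\}$. These are $\alpha$-superharmonic, being minima of a constant and a Riesz kernel \cite{Lan72}, so $\nu\geq0$. Moreover, $\psi$ is smooth with bounded derivatives, and it is a multiple of the Riesz kernel outside a fixed ball. Hence $\nu\leq C(1+|x|)^{-d-\alpha}$.

For $\rho>1$ we use the compactly supported test function
\[
\Gamma:=(d-\alpha)\int_1^\rho\Gamma^s\,s^{\alpha-d-1}\dd s=\psi(x,t)-\rho^{\alpha-d}\psi(x/\rho,t).
\]
It satisfies $\LL\Gamma\leq\rho^{-d}\nu(x/\rho,t)$. By \eqref{defect} and \eqref{dil},
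\[
\iint_{Q_\tau}w\Gamma_t+J\cdot D\Gamma\leq T\delta(d-\alpha)\int_1^\infty s^{\alpha-p-1}\dd s=C\delta .
\]
By uniform continuity, $W\leq\veps+C_\veps w$ for every $\veps>0$. Since $W$ is bounded and $\nu$ is bounded and integrable, there is $0\leq\zeta\in C_c^\infty(\R^d)$, independent of $\rho$, such that
\[
\iint_{Q_\tau}W\LL\Gamma\leq\delta+\rho^{-d}\iint_{Q_T}w(x,t)\zeta(x/\rho)\dd x\dd t .
\]
Finally, \eqref{K} with the test function $\rho^{-d}\zeta(x/\rho)$ gives
\[
\rho^{-d}\int w(x,t)\zeta(x/\rho)\dd x\leq\rho^{-d}\int w(x,0)\zeta(x/\rho)\dd x+C_\zeta(\rho^{-1}+\rho^{-\alpha}).
\]
For $\rho$ large, we obtain \eqref{goal} with $\tilde\Phi=\Gamma(\cdot,0)+T\rho^{-d}\zeta(\cdot/\rho)$.

\medskip
\noindent\emph{Case (c) with $\alpha=d=2$.}
Let $\rho=e^{1/\delta}$, take $\chi$ with $\eta=\delta\rho^{-2}$, and put $\Gamma=\delta\int_1^\rho\Gamma^s\,s^{-1}\dd s$. This is a superposition, of total weight at most $1$, of the functions $\min\{1,\delta\log^+(\rho a/|x|)\}$. Hence $\int(\Delta\Gamma)^+\dd x\leq2\pi\delta$. By \eqref{defect} and \eqref{dil}, the remaining terms in the last integral of \eqref{K} contribute at most $T\delta$. Thus \eqref{goal} holds with $\tilde\Phi=\Gamma(\cdot,0)$.
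\end{proof}

\section{Proof of Theorem \ref{neg}}\label{sec:neg}

We write $x=(x_1,x_2,x')$ with $x'=(x_3,\dots,x_d)$, and $\bar x=(x_1,-x_2,x')$ for the reflection of a point or vector. The unit vectors in the $x'$-variables are $e_3,\dots,e_d$. When $d=2$, everything that refers to $x'$ is omitted.

We first treat the conservation law. The background solution is odd in $x_2$. It has a standing shock on $\{x_2=0\}$ and only contact discontinuities elsewhere. The other solutions have a dent in the shock, which travels in from $x_1=-\infty$ inside a narrowing tube. Diffusion is added in the last step.

\subsection{Parameters and the flux}
Let $P=2d-3$.

\begin{lemma}\label{param}
After a permutation of the coordinates, there are $\Lambda_1,\dots,\Lambda_d>1$ with $\Lambda_1\geq\Lambda_2$, and positive numbers $\veps_k$, $k\geq k_*\geq1$, with the following properties. If $\Lambda:=\Lambda_1\cdots\Lambda_d$ and $\tau_k:=\veps_k\Lambda^{k/P}$, then
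\begin{equation}\label{eps}
\sup_k\frac{\veps_{k+1}}{\veps_k}<1,\qquad\tau_k\geq k^{-2},\qquad\sum_k\tau_k<\infty,\qquad\Big(\frac{\Lambda_i}{\Lambda}\Big)^{k/P}\leq C\omega_i(\veps_k).
\end{equation}
\end{lemma}

\begin{proof}
In case (a), let $\Lambda_i=2$. For large $k$, let $r_k$ be the smallest solution of $\omega(r_k)=2^{-(d-1)k/P}$. By concavity, $r_{k+1}\leq2^{-(d-1)/P}r_k$, and so
\[
r_k\Lambda^{k/P}=r_k\,\omega(r_k)^{-\frac d{d-1}}\leq C\int_{r_{k+1}}^{r_k}\omega(r)^{-\frac d{d-1}}\dd r .
\]
The right-hand side is summable because \eqref{O} fails. Take $\veps_k=r_k+k^{-2}\Lambda^{-k/P}$.

In case (b), arrange that $\gamma_1\leq\gamma_2$, and take $\Lambda_i=2^{1-\gamma_i}$ and $\veps_k=k^{-2}\Lambda^{-k/P}$. Since \eqref{BK} fails, $\Lambda>2$. Hence $\Lambda_i<\Lambda^{1-\gamma_i}$, which gives the last inequality in \eqref{eps}.
\end{proof}

Put
\[
\vartheta:=\Lambda_2^{1/P},\qquad A':=-\diag(\Lambda_3,\dots,\Lambda_d),\qquad A:=\diag(\Lambda_1,\Lambda_2,A').
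\]
For $0\leq k<P$, we define $q_k>1$ and $m_k,c_k\in\R^{d-2}$ as follows. Let $c_0=0$. If $k$ is even, let $q_k=\vartheta$ and $m_k=0$. If $k$ is odd, write $k=2j-5$ with $3\leq j\leq d$, and let
\[
q_k=\vartheta\Lambda_j,\qquad m_k=\frac{q_k-\vartheta}{\vartheta-1}\,e_j,\qquad c_k=\frac{e_j}{q_k},\qquad c_{k+1}=e_j .
\]
Extend these to $k\in\Z$ by $q_{k+P}=q_k$, $c_{k+P}=\Lambda_1^{-1}A'c_k$, and $m_{k+P}=\Lambda_1(A')^{-1}m_k$. For every $k$, either $m_k=0$ or $q_kc_k=c_{k+1}$. Moreover,
\begin{equation}\label{kappa}
\kappa_k:=m_k\cdot c_{k+1}=q_k\,m_k\cdot c_k\geq0,\qquad q_k+\kappa_k=\vartheta(1+\kappa_k).
\end{equation}
Next, let $a_0=1$, $a_{k+1}=a_k/q_k$, and
\[
\sigma_k:=\Big(\frac{\Lambda_2}{\Lambda_1}\Big)^{k/P},\qquad b_k:=\sum_{l\geq k}\sigma_l(a_l-a_{l+1}),\qquad F_k:=(a_k,-b_k,a_kc_k)\in\R^d .
\]
The sequences $a_k$ and $b_k$ are positive and strictly decreasing. Since $q_0\cdots q_{P-1}=\Lambda/\Lambda_1$,
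\begin{equation}\label{F}
F_{k+P}=\Lambda^{-1}AF_k,\qquad|F_{k,i}|\leq C(\Lambda_i/\Lambda)^{k/P}.
\end{equation}

We define the flux by
\[
f(0)=0,\qquad f(\veps_k)=F_k,\qquad f(-\veps_k)=-\bar F_k\qquad(k\geq k_*),
\]
affine between consecutive nodes and constant beyond $\pm\veps_{k_*}$. We also let $f_N$ be the Lipschitz flux which agrees with $f$ at $0$ and for $|s|\geq\veps_N$, and is affine on $[-\veps_N,0]$ and on $[0,\veps_N]$. Then $f_N\to f$ uniformly.

By \eqref{eps}, \eqref{F}, and the concavity of $\omega_i$, we have $|f_i(s)|\leq C\omega_i(|s|)$ and $|f_i'(s)|\leq C\omega_i(|s|)/|s|$. Let $r=|s-\tilde s|$. If $\min\{|s|,|\tilde s|\}\leq r$, the first bound gives $|f_i(s)-f_i(\tilde s)|\leq3C\omega_i(r)$. Otherwise $s$ and $\tilde s$ have the same sign, and the second bound gives the same conclusion. Thus $f_i\in C^{\omega_i}_{\rm loc}$.

\subsection{The fronts and the tube}
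Choose points $p_k=(-\Lambda_1^{k/P},0,p_k')$, $k\in\Z$, such that
\[
p_k-p_{k+1}\ \text{ is parallel to }\ (1,0,c_{k+1}),\qquad p_{k+P}=Ap_k .
\]
This is possible. The first condition prescribes the increments, and they are consistent with the second condition. The second then reduces to a linear equation for $p_0'$ with the invertible matrix $I-A'$.

Fix $h_0>0$ with $1+h_0<(1-h_0)\Lambda_1^{1/P}$. Let $T_k$ be truncation at the levels $\pm h_0\Lambda_1^{k/P}$, and put
\[
G_k(x):=x_1+\Lambda_1^{k/P}+\frac{x_2}{\sigma_k}+T_k\big(m_k\cdot(x'-p_k')\big),\qquad n_k:=\Big(1,\frac1{\sigma_k},m_k\Big).
\]
The sets $\{G_k=0\}$ will be the contact discontinuities. We have $G_k(x)=n_k\cdot(x-p_k)$ near $p_k$, and $G_{k+P}(Ax)=\Lambda_1G_k(x)$. Furthermore,
\begin{equation}\label{G}
G_{k+1}>G_k\ \text{ on }\{x_2\geq0\},\qquad G_k\text{ is constant in the direction }F_k-F_{k+1}.
\end{equation}
The first property follows from $\sigma_{k+1}\leq\sigma_k$ and the choice of $h_0$. For the second, the first two components of $F_k-F_{k+1}$ are proportional to $(1,-\sigma_k)$, and the others vanish if $m_k\neq0$.

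The next lemma is the heart of the construction.

\begin{lemma}[The tube]\label{tube}
There are $\delta>0$ and convex polyhedra $\cC_k,\cB_k\subset\{x_2\geq0\}$, $k\in\Z$, with disjoint interiors, whose union $\cT$ is fibred by disjoint broken lines, called paths. The paths are labelled by $(Y,X)\in[0,\delta]\times[-\delta,\delta]^{d-2}$. The label is a continuous function on $\cT$, affine on each polyhedron, and $Y=0$ exactly where $x_2=0$. Moreover:
\begin{enumerate}[(a)]
\item As $x_1$ increases, each path runs through $\dots,\cC_{k+1},\cB_k,\cC_k,\dots$. Its direction is $F_k+\bar F_k$ in $\cC_k$ and $F_k+\bar F_{k+1}$ in $\cB_k$.
\item $G_k>0>G_{k-1}$ in the interiors of $\cB_k$ and $\cC_k$. The common face of these two cells has normal $\bar n_k$.
\item $A^2$ maps $\cC_k,\cB_k$ onto $\cC_{k+2P},\cB_{k+2P}$ and preserves the labels. On $\cC_0$, $(Y,X)=(x_2,x'-p_0')$.
\item $DY$ is a positive multiple of $(0,1,0)$ in $\cC_k$, and of $\vartheta n_k-\bar n_k$ in $\cB_k$.
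\end{enumerate}
\end{lemma}

\begin{proof}
For $y\geq0$ and $\xi\in\R^{d-2}$, consider the line
\[
\ell_k(y,\xi):=p_k+(0,y,\xi)+\R(1,0,c_k).
\]
It is parallel to $F_k+\bar F_k$, and it also passes through $p_{k-1}+(0,y,\xi)$. A path follows $\ell_{k+1}(y,\xi)$ up to the plane $n_k\cdot(x-p_k)=0$. It then moves in the direction
\[
g_k:=\frac{F_k+\bar F_{k+1}}{a_{k+1}}=\big(q_k+1,\,-\sigma_k(q_k-1),\,q_kc_k+c_{k+1}\big)
\]
up to the plane $\bar n_k\cdot(x-p_k)=0$, and continues along a line $\ell_k(\tilde y,\tilde\xi)$. By \eqref{kappa},
\begin{equation}\label{ng}
n_k\cdot g_k=2(1+\kappa_k),\qquad\bar n_k\cdot g_k=2(q_k+\kappa_k)=\vartheta\,n_k\cdot g_k .
\end{equation}
The first corner is $p_k+(0,y,\xi)+s_1(1,0,c_{k+1})$, and there $\bar n_k\cdot(x-p_k)=-2y/\sigma_k$. The second corner is obtained by adding $s_2g_k$. Here
\[
s_1=-\frac{y/\sigma_k+m_k\cdot\xi}{1+\kappa_k},\qquad s_2=\frac y{\sigma_k(q_k+\kappa_k)}\geq0 .
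\]
It follows that
\begin{equation}\label{step}
\tilde y=y-\sigma_k(q_k-1)s_2=\frac y\vartheta,\qquad\tilde\xi=\xi+(s_1+s_2)(c_{k+1}-c_k).
\end{equation}

Let $0\leq k<P$. Up to a term proportional to $y$, the map $\xi\mapsto\tilde\xi$ is the identity if $k$ is even. If $k=2j-5$, it multiplies the $e_j$-component by
\[
1-\Big(1-\frac1{q_k}\Big)\frac{\kappa_k}{1+\kappa_k}=\frac{q_k+\kappa_k}{q_k(1+\kappa_k)}=\frac\vartheta{q_k}=\frac1{\Lambda_j}
\]
and leaves the other components unchanged. In particular \eqref{step} is invertible, and paths extend in both directions. We label a path by the coordinates $(Y,X)$ of its line $\ell_0(Y,X)$. Composing the $P$ steps, we see that the path through $\ell_P(y,\xi)$ has the label $(y/\Lambda_2,\,-(A')^{-1}\xi+yv)$ for a fixed $v\in\R^{d-2}$.

The map $A$ sends paths to paths, and it sends $\ell_0(Y,X)$ to $\ell_P(\Lambda_2Y,A'X)$. It therefore acts on the labels by
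\[
(Y,X)\mapsto(Y,\,-X+\Lambda_2Yv).
\]
This is an involution, so $A^2$ maps every path onto itself.

Now restrict the labels to $[0,\delta]\times[-\delta,\delta]^{d-2}$. Let $\cC_k$ be the union of the legs on the lines $\ell_k$, and $\cB_k$ the union of the legs with direction $g_k$. For small $\delta$, all corners belonging to step $k$ are close to $p_k$. Then the legs in $\cC_k$ have positive length, and on $\cB_k$ we have $G_k(x)=n_k\cdot(x-p_k)$ and $G_{k-1}<0$. By the invariance under $A^2$, only finitely many $k$ have to be checked, so one $\delta$ works for all $k$.

Each cell is the image of a convex polyhedron of labels and leg parameters under an invertible affine map. The cells $\cC_{k+1},\cB_k,\cC_k$ are separated by the two planes through $p_k$, and cells further apart are separated by their $x_1$-coordinates. This proves the general assertions, (a), and (c). By \eqref{kappa} and \eqref{ng}, $G_k$ increases strictly from $0$ along $\cB_k$ and $\cC_k$, while $G_{k-1}$ increases strictly to $0$ along $\cC_k$. This proves (b).

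For (d), \eqref{step} gives $Y=\vartheta^{-k}x_2$ in $\cC_k$. In $\cB_k$, the function $(\vartheta n_k-\bar n_k)\cdot(x-p_k)$ is constant along paths by \eqref{ng}. At the first corner it equals $2y/\sigma_k=2\vartheta^{k+1}Y/\sigma_k$.
\end{proof}

The next lemma says that the surfaces $\{Y=\text{const}\}$ are strictly admissible shocks.

\begin{lemma}\label{strict}
There is $c>0$ such that $(F-F_k)\cdot DY\geq c\Lambda^{-k/P}$ for all $k$,
\begin{enumerate}[(a)]
\item in $\cC_k$, if $F$ is one of $0$, $F_l$ $(l\geq k+1)$, $-\bar F_l$ $(l\geq k+1)$;
\item in $\cB_k$, if $F$ is one of $0$, $F_l$ $(l\geq k+1)$, $-\bar F_l$ $(l\geq k+2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $A$ preserves $Y$, as we saw in the previous proof. By \eqref{F}, it is therefore enough to find a positive lower bound for each $0\leq k<P$. In (a), the second component of $F-F_k$ is at least $b_k-b_{k+1}>0$.

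In (b), let $n=\vartheta n_k-\bar n_k$ and $\alpha_l=a_l(1+m_k\cdot c_l)$. Then
\[
F_l\cdot n=(\vartheta-1)\alpha_l-\frac{\vartheta+1}{\sigma_k}b_l,\qquad-\bar F_l\cdot n=-(\vartheta-1)\alpha_l-\frac{\vartheta+1}{\sigma_k}b_l ,
\]
and $F_k\cdot n=-\bar F_{k+1}\cdot n$ by \eqref{ng}. We claim that $|\alpha_l|\leq\alpha_{k+1}=a_{k+1}(1+\kappa_k)$ for $l\geq k+1$. This is clear if $m_k=0$. Otherwise $m_k=\kappa_ke_j$, and $a_l|c_l\cdot e_j|$ is either $0$ or $a_{k+1}(\Lambda_j/\Lambda)^i$ for some $i\geq0$, which proves the claim. Hence
\[
(F-F_k)\cdot n\geq\min\Big\{2(\vartheta-1)\alpha_{k+1},\ \frac{\vartheta+1}{\sigma_k}(b_{k+1}-b_{k+2})\Big\}>0 .\qedhere
\]
\end{proof}

\subsection{Exact solutions of the conservation law}
Fix $T>0$. From now on $K<N$ are large multiples of $2P$. Constants may depend on $T$ and on the objects constructed so far, but not on $K$, $N$, or $k$. Let $\Lambda_*=\min_i\Lambda_i$. With a large constant $L$ to be chosen, let
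\[
\Pi_k:=\{x:\ |x_i|<Lk^2\Lambda_i^{k/P}\ \text{ for all }i\}.
\]
Define $V_0$ by $V_0(\bar x)=-V_0(x)$ and
\[
V_0:=\sum_{k\geq K}(\veps_k-\veps_{k+1})\mathbf 1_{\{G_k>0\}\cap\Pi_k}\qquad\text{in }\{x_2>0\}.
\]

\begin{proposition}\label{exact}
There are $L,\theta_0,I>0$ such that, for all large $K$, all $N>K$, and all $\theta\in[0,\theta_0]$, the equation $U_t+\diver f_N(U)=0$ has a compactly supported entropy solution $U_N^\theta$ with $|U_N^\theta|\leq\veps_K$ and the following properties.
\begin{enumerate}[(a)]
\item $|U_N^\theta(\cdot,0)-V_0|\leq2\veps_N$, and $\|(U_N^\theta-U_N^{\theta'})(\cdot,0)\|_1=I|\theta-\theta'|$.
\item $\|(U_N^{\theta_0}-U_N^0)(\cdot,T)\|_{L^1(\Pi_K)}=I\theta_0$.
\item If $g$ is non-decreasing, $|g(s)|\leq C_g|s|$ for $|s|\leq\veps_K$, and $\beta\in(0,1]$, then for all $h$ and $t$,
\[
\|g(U_N^\theta(\cdot+h,t))-g(U_N^\theta(\cdot,t))\|_1\leq C\,C_g\,|h|^\beta\sum_{k\geq K}k^{2d+1}\Lambda_*^{-\beta k/P}.
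\]
\end{enumerate}
\end{proposition}

\begin{proof}
We take $K$ so large that $\sum_{k\geq K}\tau_k\leq1$.

\medskip
\noindent\emph{Step 1: the background solution.}
Let
\[
v_k=\frac{F_k-F_{k+1}}{\veps_k-\veps_{k+1}},\qquad E_k(t)=\{G_k>0\}\cap(\Pi_k+tv_k)\qquad\text{for }K\leq k<N,
\]
and let $v_N=F_N/\veps_N$ and $E_N(t)=\Pi_N+tv_N$. By \eqref{G}, $E_k(t)=E_k(0)+tv_k$. By \eqref{eps} and \eqref{F}, $|v_{k,i}|\leq Ck^2\Lambda_i^{k/P}$. Hence, for $L$ large and $t\in[0,T]$, we have $E_k(t)\subset2\Pi_k$, and for $k<N$ the closure of $E_k(t)\cap\{x_2\geq0\}$ lies in $E_{k+1}(t)$.

For $x_2>0$, let $V(x,t)=\veps_k$, where $k$ is the smallest index with $x\in E_k(t)$, and let $V=0$ if there is none. Extend $V$ by $V(\bar x,t)=-V(x,t)$.

We check \eqref{Ol} for $V$ and $f_N$. A face in $\{x_2>0\}$ separates two consecutive nodes of $f_N$. Between them $f_N$ has constant slope $v_k$, and the face moves with velocity $v_k$. So \eqref{Ol} holds with equality. The same is true in $\{x_2<0\}$, with $\bar v_k$. On $\{x_2=0\}$ the values are $\pm\veps_k$, and \eqref{Ol} holds because the second component of $f_N$ is even and non-increasing in $|s|$.

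\medskip
\noindent\emph{Step 2: travel times.}
Keep only the cells $\cC_N,\cB_{N-1},\dots,\cB_K,\cC_K$ of the tube. Since $c_K=c_N=0$, the paths in $\cC_N$ and $\cC_K$ are parallel to the $x_1$-axis. Prolong $\cC_N$ to $x_1=-\infty$ and $\cC_K$ to $x_1=+\infty$, keeping the labels and the names of the cells. Put
\[
(U^+,U^-)=(\veps_k,-\veps_k)\ \text{ in }\cC_k,\qquad(U^+,U^-)=(\veps_k,-\veps_{k+1})\ \text{ in }\cB_k .
\]
By Lemma \ref{tube} (a), the paths are the trajectories of the velocity field
\[
\mathbf b:=\frac{f_N(U^+)-f_N(U^-)}{U^+-U^-}.
\]
Let $S(x)$ be the signed time needed to move from $x$ to $\{x_1=0\}$ with this velocity. It is continuous and affine on each cell. The functions $Y$, $X$, and $t+S$ are constant along trajectories.

In $\cC_k$ and $\cB_k$, the component $\mathbf b_1$ is comparable to $a_k/\veps_k$, and hence to $\Lambda_1^{k/P}/\tau_k$. By Lemma \ref{tube} (c), the $x_1$-coordinates of the corners near $p_k$ are affine functions of the label, with size and gradient $O(\Lambda_1^{k/P})$. So the time spent in a bounded cell of index $k$ is an affine function of the label with size and gradient $O(\tau_k)$. The same holds for the part of $\cC_K$ where $x_1<0$. By Lemma \ref{tube} (c), we also have $|\partial_i(Y,X)|\leq C\Lambda_i^{-k/P}$ in the cells of index $k$. Summing over the cells, we find that
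\begin{equation}\label{grad}
|\partial_iX|+|\partial_iS|\leq C\Lambda_i^{-k/P}\quad\text{in $\cC_k$ and $\c B_k$},
\end{equation}
and that $S\leq C\sum_{k\geq K}\tau_k$ outside $\cC_N$. Since $\sum\tau_k<\infty$, we can take $K$ so large that
\begin{equation}\label{fast}
S<T/4\quad\text{outside }\cC_N,\ \text{ for every }N .
\end{equation}
Points of $\cC_k$ or $\cB_k$ with $|S|\leq T$ satisfy $|x_i|\leq Ck^2\Lambda_i^{k/P}$. For $L$ large they lie in $\Pi_k+tv_k$ for all $t\in[0,T]$, and then $V=U^+$ a.e.\ there by Lemma \ref{tube} (b).

\medskip
\noindent\emph{Step 3: the dent.}
For $0\leq\theta\leq\theta_0<\delta$, let
\begin{align*}
\Psi(X,s)&:=\big(1-|X|_\infty/\delta-|4s/T-2|\big)^+,\\
Z(x,t)&:=Y(x)-\theta\,\Psi\big(X(x),t+S(x)\big).
\end{align*}
The \emph{dent} is the set of $(x,t)$ with $x$ in the tube and $Z(x,t)<0$. We define
\[
U_N^\theta:=U^-\ \text{ in the dent},\qquad U_N^\theta:=V\ \text{ elsewhere}.
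\]
In the dent $T/4<t+S<3T/4$, so $|S|<T$. The closure of the dent meets the boundary of the tube only in $\{x_2=0\}$. The function $U_N^\theta$ is piecewise constant on finitely many polyhedra, and we check \eqref{Ol} on the faces not covered by Step 1.

Across the base of the dent, in $\{x_2=0\}$, there is no jump. Indeed, only the cells $\cC_k$ meet this plane in a face, and there the value is $-\veps_k$ on both sides.

Inside the dent, the only jumps are between $\cB_k$ and $\cC_k$, from $-\veps_{k+1}$ to $-\veps_k$. This face is stationary with normal $\bar n_k$. Between the two values $f_N$ has slope $\bar v_k$, and $\bar v_k\cdot\bar n_k=0$ by \eqref{G}. So \eqref{Ol} holds with equality.

The remaining faces lie in $\{Z=0\}$ and separate $U^-$ from $U^+$, with $n=(\partial_tZ,DZ)$. Equality at $s=U^-$ holds because $\partial_tZ+\mathbf b\cdot DZ=0$. As $f_N$ is piecewise affine, it remains to check \eqref{Ol} at the nodes $s\in(U^-,U^+)$. In a cell of index $k$, the values $f_N(s)$ at these nodes are among those listed in Lemma \ref{strict}. By that lemma, \eqref{F}, \eqref{grad}, and $|s-U^+|\leq2\veps_k\leq2\Lambda^{-k/P}$, the left-hand side of \eqref{Ol} is at least
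\[
c\Lambda^{-k/P}-C\theta\Big(\veps_k+\sum_i(\Lambda_i/\Lambda)^{k/P}\Lambda_i^{-k/P}\Big)\geq(c-C'\theta)\Lambda^{-k/P}.
\]
This is positive for small $\theta_0$, independently of $k$, $K$, and $N$. By Lemma \ref{oleinik}, $U_N^\theta$ is an entropy solution.

\medskip
\noindent\emph{Step 4: properties (a) and (b).}
At $t=0$ the dent lies in $\cC_N$, by \eqref{fast}. There $U_N^\theta=-\veps_N$ and $0\leq V_0\leq\veps_N$. Also $|V(\cdot,0)-V_0|\leq\veps_N$ everywhere. This proves the first part of (a). At $t=T$ the dent lies in $\{S<0\}\subset\cC_K$, and in $\Pi_K$ by Step 2.

For $k\in\{K,N\}$ we have $a_k=(\Lambda_2\cdots\Lambda_d)^{-k/P}$. By Lemma \ref{tube} (c), in $\cC_k$,
\[
\dd x=\frac{a_k}{\veps_k}(\Lambda_2\cdots\Lambda_d)^{k/P}\dd S\dd Y\dd X=\frac1{\veps_k}\dd S\dd Y\dd X .
\]
Since $U^+-U^-=2\veps_k$ there, the two identities follow with $I=2\iint\Psi\dd X\dd s$.

\medskip
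\noindent\emph{Step 5: property (c).}
Fix $t$, and let $\Omega_k$ be one of the two sets $\{\pm U_N^\theta(\cdot,t)\geq\veps_k\}$, $K\leq k\leq N$. It is contained in $2\Pi_k$. Its boundary involves only $\partial E_k(t)$ or its reflection, the plane $\{x_2=0\}$, and the part of the dent in cells of index at most $k$. It is therefore covered by $Ck$ hyperplanes, and almost every line parallel to an axis meets it at most $Ck$ times. The box $\Pi_k$ has volume $Ck^{2d}\Lambda^{k/P}$ and sides at least $\Lambda_*^{k/P}$. Hence
\[
\|\mathbf 1_{\Omega_k}(\cdot+h)-\mathbf 1_{\Omega_k}\|_1\leq Ck^{2d+1}\Lambda^{k/P}\min\{1,|h|\Lambda_*^{-k/P}\}.
\]
The function $g(U_N^\theta(\cdot,t))$ is a linear combination of these indicators, with coefficients bounded by $C_g\veps_k\leq C_g\Lambda^{-k/P}$. Since $\min\{1,a\}\leq a^\beta$, property (c) follows.
\end{proof}

\subsection{Adding the diffusion}

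\begin{proof}[Proof of Theorem \ref{neg}]
The flux $f$ was defined above, and it does not depend on $T$, $\LL$, or $\varphi$. We may assume that $\varphi(0)=0$, so that $|\varphi(s)|\leq C_\varphi|s|$ for $|s|\leq1$. Let $\varphi_N$ be the piecewise affine interpolant of $\varphi$ on $N^{-1}\Z$. It is non-decreasing and locally Lipschitz, obeys the same bound, and converges to $\varphi$ locally uniformly.

Let $u_N^\theta$ be the solution from Theorem \ref{known} with nonlinearities $f_N,\varphi_N$ and initial datum $\varrho*U_N^\theta(\cdot,0)$. By Lemma \ref{kuz} and Proposition \ref{exact} (c),
\[
\sup_{t\in[0,T]}\|(u_N^\theta-U_N^\theta)(\cdot,t)\|_1\leq C\sum_{k\geq K}k^{2d+1}\Lambda_*^{-\beta k/P},
\]
where $C$ is independent of $K$, $N$, and $\theta$. We now fix $K$ so large that the right-hand side is at most $I\theta_0/4$. Then Proposition \ref{exact} (b) gives
\begin{equation}\label{apart}
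\|(u_N^{\theta_0}-u_N^0)(\cdot,T)\|_{L^1(\Pi_K)}\geq I\theta_0/2\qquad\text{for all }N .
\end{equation}

By Proposition \ref{exact} (a), the initial data converge uniformly to
\[
u_0:=\varrho*V_0,
\]
which does not depend on $\theta$. The contraction in Theorem \ref{known} and Proposition \ref{exact} (a) and (c) give
\[
\|u_N^\theta(\cdot+h,t)-u_N^\theta(\cdot,t)\|_1\leq C|h|,\qquad\|(u_N^\theta-u_N^{\theta'})(\cdot,t)\|_1\leq I|\theta-\theta'| .
\]
By Lemma \ref{compact} and a diagonal argument over a dense set of $\theta$, there is one subsequence along which $u_N^\theta\to u^\theta$ in $C([0,T];L^1_{\rm loc})$ for every $\theta\in[0,\theta_0]$. Each $u^\theta$ is an entropy solution of \eqref{E} with initial datum $u_0$. The function
\[
\theta\mapsto\|(u^\theta-u^0)(\cdot,T)\|_{L^1(\Pi_K)}
\]
is continuous, vanishes at $0$, and is positive at $\theta_0$ by \eqref{apart}. Hence there is a continuum of distinct solutions.

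It remains to check the properties of $u_0$. It is smooth, and $Du_0\in L^1$ by the translation estimate at $t=0$. It tends to $0$ at infinity, because $|V_0|\leq\veps_{k+1}$ outside $\Pi_k$. Finally, for $p>1$,
\[
\int|V_0|^p\dd x\leq\sum_{k\geq K}\veps_k^p|\Pi_k|\leq C\sum_{k\geq K}k^{2d}\Lambda^{-(p-1)k/P}<\infty .\qedhere
\]
\end{proof}

\end{document}
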